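\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pf}{\noindent{\it Proof. }}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{definition}[subsubsection]{Definition}
\numberwithin{equation}{subsection}

\title[Homogenization of integro-differential equations]{Stochastic homogenization of fully nonlinear integro-differential equations with nonsymmetric positive kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

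\begin{abstract}
We prove that uniformly elliptic fully nonlinear integro-differential equations of order $\sigma\in(0,2)$ homogenize in random media with finite range of dependence, in every dimension $n>\sigma$. The error is algebraic outside an event of stretched exponentially small probability. The operator need not be convex, and its kernels may be nonsymmetric if $\sigma\ne1$. The Alexandroff-Bakelman-Pucci estimate, on which the earlier theory rests, is false in this class and is not used. We also show that homogenization can fail in this class when the medium is only stationary and ergodic.
\end{abstract}

\maketitle

\section{Introduction}

Consider a pure jump process in $\R^n$ whose jump rates are comparable to those of the isotropic stable process of order $\sigma\in(0,2)$. We write its generator as
\begin{equation}\label{lin}
\cL u(x)=\int_{\R^n}\mu(u,x,y)K(x,y)\,dy,\qquad
\frac{\lambda}{|y|^{n+\sigma}}\le K(x,y)\le\frac{\Lambda}{|y|^{n+\sigma}},
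\end{equation}
where
\[
\mu(u,x,y)=\begin{cases}
u(x+y)-u(x)-\nabla u(x)\cdot y,&1<\sigma<2,\\
\frac12[u(x+y)+u(x-y)]-u(x),&\sigma=1,\\
u(x+y)-u(x),&0<\sigma<1.
\end{cases}
\]
This choice makes the class invariant under dilations. It contains all operators with even kernels obeying the bounds in \eqref{lin}, and for $\sigma\ne1$ no symmetry is imposed.

When two players control the jump rates and a running cost, the value of their game solves an Isaacs equation. If the medium varies on a small scale $\ep$, the Dirichlet problem in a domain $U$ is
\begin{equation}\label{isaacs}
\begin{cases}
\displaystyle\inf_a\sup_b\Bigl\{\int_{\R^n}\mu(u,x,y)K_{ab}\bigl(\tfrac x\ep,y\bigr)dy+k_{ab}\bigl(\tfrac x\ep\bigr)\Bigr\}=k(x)&\text{in }U,\\
u=g&\text{in }\R^n\setminus U.
\end{cases}
\end{equation}
We take the coefficients $K_{ab}$ and $k_{ab}$ to be random. The question is whether $u$ is close to the solution $\bar u$ of a deterministic, translation invariant equation.

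Caffarelli and Silvestre \cite{CS} built the viscosity theory for even kernels, and Kim and Lee \cite{KL} carried it to nonsymmetric kernels with $1<\sigma<2$. They obtained a comparison principle, a version of the Alexandroff-Bakelman-Pucci (A-B-P) estimate, a Harnack inequality, and H\"older and $C^{1,\alpha}$ estimates. For second order equations, these are the tools that lead to homogenization. For \eqref{isaacs} they have not sufficed, and we take another route. (In \cite{KL} the gradient term is cut off outside a ball. This changes \eqref{lin} by a bounded drift, which we do not treat.)

\subsection{The differences between local and nonlocal homogenization}
Three features separate \eqref{isaacs} from its second order counterpart.

$\bullet$ The classical A-B-P estimate says that a diffusion spends little time in a set of small measure. This is what turns the ergodic theorem into information on solutions. For the class \eqref{lin}, Jiang and Xu \cite{JX} have shown that such integral estimates fail. The versions in \cite{CS,KL} involve suprema of the right-hand side over cubes, so they do not see the density of a finely mixed set.

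$\bullet$ The influence of a distant part of the medium decays only like a power of the distance.

$\bullet$ In compensation, a fixed fraction of the long jumps lands uniformly, whatever the players do. A diffusion has no such jumps.

\subsection{History and New results}
Homogenization of linear nondivergence equations in stationary ergodic media goes back to Papanicolaou and Varadhan \cite{PV}. The fully nonlinear theorem is due to Caffarelli, Souganidis and Wang \cite{CSW}. Under mixing assumptions, Caffarelli and Souganidis \cite{CSo} found a rate of convergence, and Armstrong and Smart \cite{AS} found an algebraic one. All these proofs use the A-B-P estimate.

For \eqref{isaacs} with even kernels that are homogeneous in $y$, the periodic case was settled by Schwab \cite{S1}; see \cite{CRT} for recent work on periodic rates. The closest earlier result to ours is \cite{S2}. There Schwab proves qualitative homogenization in stationary ergodic media for classes in which an A-B-P type estimate holds. By Guillen and Schwab \cite{GS}, this covers kernels of the form $y^TA(x)y\,|y|^{-n-\sigma-2}$. The general case was left open. Linear long range random walks in balanced environments are studied in \cite{CCKW}.

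We prove the following for $0<\sigma<2$ and $n>\sigma$.

$\bullet$ Every elliptic operator of order $\sigma$ in a stationary medium with range of dependence $\ep$ has a deterministic, translation invariant effective operator with the same ellipticity constants, and
\[
\PP\bigl(\|u-\bar u\|_{L^\infty}>C\ep^\delta\bigr)\le C\exp(-\ep^{-\delta})
\]
(Theorem \ref{main}). We assume neither convexity nor any regularity or homogeneity of the kernels in $y$. One exceptional event serves for all normalized data.

$\bullet$ If the kernels in \eqref{isaacs} are homogeneous in $y$, the effective operator does not depend on $\ep$ (Corollary \ref{homog}). This answers the question of \cite{S2} for media with finite range of dependence, with an algebraic rate.

$\bullet$ The theorem of \cite{CSW} does not extend to the class \eqref{lin}. There is a linear equation with even kernel, in a stationary ergodic medium, whose solutions stay random at arbitrarily large scales (Theorem \ref{counter}).

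Our constants are not uniform as $\sigma\to2$. We do not treat $n=1$ with $\sigma\ge1$, nor homogeneous kernels in media that are only ergodic.

\subsection{Key Observations}
The proof uses only the comparison principle and explicit barriers.

$\bullet$ At scale $r$ we remove from the operator a uniform jump of length $mr$, where $m$ is large, and solve the discounted equation for what remains. When $r$ is doubled, the discounted solution is replaced by a weighted mean of its former values. We cannot control most of the weights. However, a portion $\eta\approx m^{-\sigma}$ falls on plain spatial averages.

$\bullet$ In $L^p$ of the probability space, the uncontrolled weights enlarge the fluctuations by at most a factor $1+C/p$. A spatial average runs over about $m^n$ nearly independent cubes, so it is almost deterministic in $L^p$ if $p\ll m^n$. Since $n>\sigma$, we can take $p$ to be a large multiple of $m^\sigma$. The fluctuations then contract at every step.

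The use of long jumps is in the spirit of the H\"older estimate of Silvestre \cite{Si}, and the contraction recalls laws of large numbers for hierarchical averages \cite{W}. Discounted correctors and perturbed test functions \cite{E} are standard devices.

\subsection{Outline of Paper}
Section \ref{s2} contains the definitions, the barriers and the comparison principle. In Section \ref{s3} we prove the decay of fluctuations and construct correctors. In Section \ref{s4} we define the effective operator and prove the error estimate. Section \ref{s5} gives the ergodic counterexample.

\section{Viscosity Solutions}\label{s2}

\subsection{Definitions}
Fix $\sigma\in(0,2)$, an integer $n>\sigma$, and $0<\lambda\le\Lambda$. Constants depend only on these numbers, and on the domain $U$ when one is present. We write $\la x\ra=(1+|x|^2)^{1/2}$ and $Q_r(z)=z+[-r,r]^n$.

Let $X$ be the space of functions $f$ with
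\[
\|f\|=\int_{\R^n}|f(y)|\,|y|^{-n-\sigma}dy<\infty,
\]
and set
\[
\cM^+f=\Lambda\|f^+\|-\lambda\|f^-\|,\qquad \cM^-f=-\cM^+(-f).
\]
The operator $\cM^+$ is subadditive. We write $\mu(u,x)$ for the function $y\mapsto\mu(u,x,y)$, and $\mu(u,x;p)$ for the same expression with $p$ in place of $\nabla u(x)$. We abbreviate $\cM^\pm\mu(u,x)$ to $\cM^\pm u(x)$.

\begin{definition}
A map $F:X\times\R^n\to\R$ is \emph{elliptic} if
\begin{equation}\label{ell}
\cM^-(f_1-f_2)\le F(f_1,x)-F(f_2,x)\le\cM^+(f_1-f_2)
\end{equation}
and, for some constant $L_0$,
\begin{equation}\label{lip}
|F(0,x)|\le L_0,\qquad |F(f,x)-F(f,x')|\le L_0|x-x'|(1+\|f\|).
\end{equation}
It is \emph{normalized} if $|F(0,x)|\le1$. We write $\cJ u(x)=F(\mu(u,x),x)$.
\end{definition}

This includes the operator in \eqref{isaacs} when $|y|^{n+\sigma}K_{ab}$ and $k_{ab}$ are uniformly bounded and uniformly Lipschitz in $x$. Condition \eqref{lip} serves only to make the equations well posed. Our error estimates do not depend on $L_0$.

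\begin{definition}
A \emph{medium of scale $\ep$} is a random normalized elliptic $F$, with a deterministic $L_0$, that has two properties.

$(a)$ Its law is invariant under translations of $x$ by $\ep\Z^n$.

$(b)$ The families $\{F(f,x):f\in X,\ x\in V\}$ and $\{F(f,x):f\in X,\ x\in V'\}$ are independent whenever $\dist(V,V')\ge\ep$.
\end{definition}

\begin{definition}\label{visc}
Let $\nu\ge0$ and let $k$ be continuous. A bounded upper semicontinuous function $u$ on $\R^n$ is a \emph{subsolution} of $\cJ u-\nu u=k$ in $U$ if the following holds. Whenever a $C^2$ function $\varphi$ touches $u$ locally from above at $x\in U$, the function $f=\mu(u,x;\nabla\varphi(x))$ lies in $X$ and $F(f,x)-\nu u(x)\ge k(x)$. Supersolutions and solutions are defined accordingly.
\end{definition}

This is equivalent to the definition in \cite{CS,KL}, in which $u$ is replaced by $\varphi$ in a ball $B_s(x)$. Indeed, the resulting functions $\mu$ decrease to $f$ as $s\downarrow0$. Their positive parts are bounded in $X$, hence so are their negative parts by \eqref{ell}, and monotone convergence applies.

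\subsection{Special Functions}

\begin{lemma}\label{weights}
There is $\gamma\in(0,1]$ with $\gamma<\sigma$ such that, for all $x\in\R^n$,

$(a)$ $\|\mu(\la\cdot\ra^\theta,x)\|\le C\theta$ for $0<\theta\le\gamma$;

$(b)$ $\cM^-\la\cdot\ra^\gamma(x)>0$.
\end{lemma}

\pf We start with $(b)$. If $\sigma>1$, take $\gamma=1$ and use strict convexity. If $\sigma\le1$, put $R=\la x\ra$ and $\psi(y)=R^{-\gamma}\la x+Ry\ra^\gamma$. Then $\psi(0)=1$ and $\psi(y)\ge(|y|-1)_+^\gamma$. Moreover $\psi$ is bounded in $C^2(B_{1/2})$, uniformly in $x$ and $\gamma$. So $\|\mu(\psi,0)^-\|\le C$, while $\|\mu(\psi,0)^+\|\to\infty$ uniformly in $x$ as $\gamma\uparrow\sigma$. This gives $(b)$ for $\gamma$ close to $\sigma$.

For $(a)$, the first and second derivatives of $\la\cdot\ra^\theta$ are bounded by $C\theta$, and
\begin{equation}\label{theta}
|\la x+y\ra^\theta-\la x\ra^\theta|\le(1+|y|)^\theta-1\le\frac\theta\gamma\bigl((1+|y|)^\gamma-1\bigr).
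\end{equation}
Integration gives the claim. \qed

From now on, $U$ is a bounded open set satisfying a uniform exterior ball condition.

\begin{lemma}\label{barrier}
$(a)$ There is $\Psi\in C_c^\infty(\R^n\setminus\overline U)$ with $\Psi\ge0$ and $\cM^-\Psi\ge1$ in $U$.

$(b)$ There are $\beta\in(0,1)$ and $c>0$ such that, for each of the exterior balls $B$, the function $\psi_B=\dist(\cdot,B)^\beta$ satisfies $\cM^+\psi_B\le-c$ in $U$.
\end{lemma}

\pf For $(a)$, take a large multiple of any nonnegative bump function supported outside $\overline U$.

For $(b)$, let $x\in U$, $d=\dist(x,B)$ and $\psi(y)=d^{-\beta}\psi_B(x+dy)$. Then $\psi(0)=1$ and $\psi\le(1+|y|)^\beta$, and $|\nabla\psi|+|D^2\psi|\le C\beta$ in $B_{1/2}$. By \eqref{theta}, $\|\mu(\psi,0)^+\|\le C\beta$. On the other hand, $\psi$ vanishes on a ball contained in $B_3$ whose radius is bounded below. There $\mu(\psi,0)\le-1/4$ if $\beta$ is small. Hence $\cM^+\psi_B(x)\le-cd^{\beta-\sigma}$ for small $\beta$, and $d\le\operatorname{diam}U$. \qed

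\subsection{Comparison principle}
The next lemma is proved by doubling variables. We couple the jump $y$ with the jump $(1-s)y$, in the spirit of \cite{GMS}.

\begin{lemma}\label{comp}
Let $F$ be elliptic, $f\in X$ and $\nu\ge0$. In an open set $V$, let $u$ be a subsolution of $F(\mu(u,x),x)-\nu u=k_1$ and $v$ a supersolution of $F(f+\mu(v,x),x)-\nu v=k_2$. Let $\psi$ be continuous with $\sup|\psi|\la x\ra^{-\gamma}<\infty$. If $u-v-\psi$ attains its maximum over $\R^n$ at $x_0\in V$ and $\psi$ is $C^2$ near $x_0$, then
\[
(k_1-k_2)(x_0)+\nu(u-v)(x_0)\le\cM^+\bigl(\mu(\psi,x_0)-f\bigr).
\]
\end{lemma}

\pf In this proof the constants may depend on all the data. By Lemma \ref{weights}$(a)$ we may add to $\psi$ a small multiple of $\la x-x_0\ra^\gamma$. So we may assume that the maximum is strict and that $\psi\to\infty$ at infinity. Let $(x_t,x_t')$ maximize
\[
(u-\psi)(x)-v(x')-|x-x'|^2/2t,
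\]
and put $d=|x_t-x_t'|$ and $p=(x_t-x_t')/t$. As $t\to0$, both points tend to $x_0$, $d^2/t\to0$, and $u(x_t)-v(x_t')\to(u-v)(x_0)$. Set
\begin{align*}
a(y)&=(u-\psi)(x_t+y)-(u-\psi)(x_t)-p\cdot y,\\
b(y)&=v(x_t'+y)-v(x_t')-p\cdot y.
\end{align*}
If $\sigma=1$, replace $a$ and $b$ by their even parts. Maximality gives
\begin{equation}\label{ab}
a(y)-b(y')\le|y-y'|^2/2t\qquad\text{for all }y,y'.
\end{equation}
In particular $a\le b$. By Definition \ref{visc}, the functions
\[
f_u=\mu(u,x_t;p+\nabla\psi(x_t)),\qquad f_v=\mu(v,x_t';p)
\]
lie in $X$, and $f_u-f_v=\mu(\psi,x_t)+a-b$. Let $H=\|b-a\|$. The two viscosity inequalities, \eqref{ell} and \eqref{lip} give
\begin{equation}\label{dbl}
\begin{split}
&k_1(x_t)-k_2(x_t')+\nu\bigl(u(x_t)-v(x_t')\bigr)\\
&\qquad\le\cM^+\bigl(\mu(\psi,x_t)-f\bigr)-\lambda H+L_0d\bigl(1+\|f\|+\|f_v\|\bigr).
\end{split}
\end{equation}

Let $\|\cdot\|'$ be the part of the norm coming from $B_1$. Then $\|f_v\|\le\|b\|'+C(1+|p|)$. For $0<s<1/2$, apply \eqref{ab} to the pairs $(y,(1-s)y)$ and $((1-s)y,y)$ and integrate. A change of variables yields
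\[
\|a^+\|'\le(1-s)^\sigma\|b^+\|'+Cs^2/t,\qquad
\|b^-\|'\le(1-s)^\sigma\|a^-\|'+Cs^2/t.
\]
Since $\|b^+\|'\le\|a^+\|'+H$ and $\|a^-\|'\le\|b^-\|'+H$, it follows that
\[
\|b\|'\le C(H/s+s/t).
\]
If $d>0$, take $s$ to be a large fixed multiple of $d$. In all cases the last two terms of \eqref{dbl} add up to at most $C(d+d^2/t)$. Finally, $\mu(\psi,x_t)\to\mu(\psi,x_0)$ in $X$ by dominated convergence. We conclude by letting $t\to0$. \qed

\begin{cor}\label{exist}
Let $F$ be elliptic.

$(a)$ For $\nu>0$, the equation $\cJ u=\nu u$ in $\R^n$ has a unique bounded solution, and $\nu|u|\le\sup|F(0,\cdot)|$.

$(b)$ For $\nu\ge0$, $g\in C^2_b(\R^n)$ and bounded continuous $k$, the equation $\cJ u-\nu u=k$ in $U$ has a unique continuous solution with $u=g$ outside $U$.

$(c)$ In $(b)$, let $F$ be normalized, $\nu=0$ and $\|g\|_{C^2}+\|k\|_{C^{0,1}}\le1$. Then $|u-g|\le C\dist(\cdot,\R^n\setminus U)^\beta$. If $F$ does not depend on $x$, then also $\|u\|_{C^\beta(\R^n)}\le C$.
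\end{cor}

\pf Lemma \ref{comp} with $f=0$, $\psi=s\la x\ra^\gamma$ and $s\downarrow0$ gives comparison in $\R^n$ when $\nu>0$. With $\psi=-s\Psi$ it gives
\begin{equation}\label{mp}
\sup(u-v)\le\sup_{\R^n\setminus V}(u-v)^++C\sup_V(k_2-k_1)^+
\end{equation}
for every open $V\subset U$. Existence now follows from Perron's method (see \cite{M}). The barriers are constants in $(a)$. In $(b)$ they are the functions $g\pm C\psi_B$, with $\psi_B$ truncated above its values on $U$. These barriers also give the first bound in $(c)$. For the second, apply \eqref{mp} to $u(\cdot+z)$ and $u$ in $U\cap(U-z)$. \qed

By stability and uniqueness, these solutions depend continuously, and hence measurably, on $F$. The solution in $(b)$ depends only on $F(\cdot,x)$ for $x\in U$.

\section{Decay estimates for approximate correctors}\label{s3}

Throughout this section, $F$ is a medium of scale $1$.

\subsection{Approximate correctors}
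Let $m$ be a large integer, to be fixed in Theorem \ref{decay}, and put
\[
\eta=\lambda n^{-(n+\sigma)/2}m^{-\sigma}<1 .
\]
For $r\in\{1,2,4,\dots\}$, let $\cA_ru(x)$ be the mean of $u$ over $Q_{mr}(x)$, and define
\[
\cJ_ru=\cJ u-\eta r^{-\sigma}(\cA_ru-u).
\]
The subtracted term is the integral of $\mu(u,x)$ against the kernel $\eta r^{-\sigma}(2mr)^{-n}\mathbf 1_{Q_{mr}(0)}$. This kernel is at most $\frac\lambda2|y|^{-n-\sigma}$. So $\cJ_r$ is elliptic with constants $\lambda/2$ and $\Lambda$, and Section \ref{s2} applies to it.

Let $u_r$ be the bounded solution of $\cJ_ru_r=r^{-\sigma}u_r$ in $\R^n$, and set $h_r=r^{-\sigma}u_r$. Then $|h_r|\le1$, and the law of $h_r$ is invariant under integer translations. By Definition \ref{visc},
\begin{equation}\label{err}
\cJ u_r=(1-\eta)h_r+\eta\cA_rh_r .
\end{equation}

For a parameter $0<\theta\le\gamma/2$ we use the weighted norms
\[
[G]_{r,z}=\sup_x|G(z+x)|\,\la x/r\ra^{-\theta},\qquad [G]_r=[G]_{r,0}.
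\]
Note that $[G]_{2r}\le2^\theta[G]_r$, and that $[G]_{r,x}\le C[G]_{r,z}$ for $x\in Q_r(z)$. In the next two lemmas the constants do not depend on $m$ or $\theta$.

\begin{lemma}\label{loc}
$(a)$ Let $v$ and $G$ be bounded and continuous, with $\cJ_rv-r^{-\sigma}v=G$ in $\R^n$. Then
\[
[h_r-r^{-\sigma}v]_r\le(1+C\theta)[G]_r .
\]

$(b)$ Let $V$ be a ball and $c\in\R$. Let $\hat u$ solve $\cJ_r\hat u=r^{-\sigma}\hat u$ in $V$ with $\hat u=r^\sigma c$ outside $V$, and set $\hat h=r^{-\sigma}\hat u$. If $L\ge1$ and $B_{Lr}(z)\subset V$, then
\[
|h_r(z)-\hat h(z)|\le CL^{-\gamma/2}[h_r-c]_{r,z}.
\]
\end{lemma}

\pf $(a)$ Let $S>[G]_r$ and $\psi=r^\sigma S(\la x/r\ra^\theta+C_0\theta)$. By Lemma \ref{weights}$(a)$ we can choose $C_0$ so that $\Lambda\|\mu(\psi,x)\|\le C_0\theta S$. The function $u_r-v-\psi$ attains its maximum. At that point Lemma \ref{comp} gives
\[
r^{-\sigma}(u_r-v)\le|G|+C_0\theta S\le r^{-\sigma}\psi .
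\]
So $u_r-v\le\psi$ everywhere. The same holds for $v-u_r$.

$(b)$ We may take $z=0$. Let $S>[h_r-c]_r$ and
\[
\psi=r^\sigma SL^{-\gamma/2}(\la x/r\ra^\gamma+C_0).
\]
Outside $V$ we have $\la x/r\ra\ge L$, so $|u_r-\hat u|\le r^\sigma S\la x/r\ra^{\gamma/2}\le\psi$ there. A positive maximum of $\pm(u_r-\hat u)-\psi$ in $V$ is excluded as in $(a)$. \qed

\subsection{Key Lemma}
The following lemma says that the spatial averages of $h_r$ fluctuate much less than $h_r$ itself, even in high moments. We write $\|\cdot\|_p$ for the norm of $L^p(\PP)$.

\begin{lemma}\label{key}
Let $p=(n+1)/\theta$ and $c\in\R$, and put
\[
D=\bigl\|[h_r-c]_r\bigr\|_p,\qquad a=\E\int_{[0,1]^n}h_r .
\]
Then $|a-c|\le CD$. Moreover, for every $L\ge1$ and for $\cA=\cA_r$ or $\cA=\cA_{2r}$,
\[
\bigl\|[\cA h_r-a]_r\bigr\|_p\le\xi D,\qquad
\xi=C\Bigl(L^{-\gamma/2}+m^{-1/2}+\bigl(pL^nm^{-n}\bigr)^{1/2}\Bigr).
\]
\end{lemma}

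\pf The first claim is clear. For the second we treat $\cA_r$; the proof for $\cA_{2r}$ is the same with $2m$ in place of $m$. For $z\in\Z^n$ put $S_z=[h_r-c]_{r,z}$. By stationarity, $\|S_z\|_p=D$.

Split $Q_{mr}(0)$ into $m^n$ cubes $Q_r(z_i)$ with $z_i\in\Z^n$, and let $H_i$ be the mean of $h_r$ over $Q_r(z_i)$. Then $\E H_i=a$. Let $\hat h_i$ be the function of Lemma \ref{loc}$(b)$ for the ball $V_i=B_{(L+\sqrt n)r}(z_i)$, and let $\hat H_i$ be its mean over $Q_r(z_i)$. That lemma gives $|H_i-\hat H_i|\le CL^{-\gamma/2}S_{z_i}$. Hence
\[
\|H_i-\hat H_i\|_p\le CL^{-\gamma/2}D,\qquad \|\hat H_i-\E\hat H_i\|_p\le CD .
\]
The variable $\hat H_i$ depends only on the medium in $V_i$. So the indices can be split into at most $CL^n$ classes, in each of which the $\hat H_i$ are independent. For independent centered variables $Y_i$ and $p\ge2$, the Marcinkiewicz-Zygmund inequality states that
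\[
\Bigl\|\sum Y_i\Bigr\|_p\le C\sqrt p\,\Bigl(\sum\|Y_i\|_p^2\Bigr)^{1/2}
\]
with an absolute constant. We apply it in each class and sum over the classes by the Cauchy-Schwarz inequality. This gives
\[
\|\cA_rh_r(0)-a\|_p\le C\Bigl(L^{-\gamma/2}+\bigl(pL^nm^{-n}\bigr)^{1/2}\Bigr)D .
\]

For $x\in Q_r(0)$, the cubes $Q_{mr}(x)$ and $Q_{mr}(0)$ differ by a set of relative measure at most $C/m$. On that set $|h_r-c|\le Cm^\theta S_0$. Since $\theta\le1/2$,
\[
|\cA_rh_r(x)-\cA_rh_r(0)|\le Cm^{-1/2}S_0 .
\]
By stationarity, the variables $Z_z=\sup_{Q_r(z)}|\cA_rh_r-a|$, $z\in2r\Z^n$, therefore satisfy $\|Z_z\|_p\le\xi D$. Finally,
\[
[\cA_rh_r-a]_r^p\le C^p\sum_{z\in2r\Z^n}\la z/r\ra^{-\theta p}Z_z^p ,
\]
and $\theta p=n+1$. Taking expectations proves the lemma, after enlarging the constant in $\xi$. \qed

\subsection{Geometric Decay of Fluctuations}

\begin{thm}\label{decay}
There are $m$, $\theta$ and $\delta_0>0$, depending only on $n,\sigma,\lambda,\Lambda$, with the following property. For every medium $F$ of scale $1$ there is a number $\bar c\in[-1,1]$ such that
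\[
\E\,[h_r-\bar c]_r\le Cr^{-\delta_0}\qquad\text{for } r=1,2,4,\dots
\]
\end{thm}

\pf Let $\tau=2^{-\sigma}$ and $p=(n+1)/\theta$. We define numbers $c_r$ by induction, starting from $c_1=0$, and put $D_r=\|[h_r-c_r]_r\|_p$. Then $D_1\le1$.

By \eqref{err} and the definition of $\cJ_{2r}$,
\[
\cJ_{2r}u_r-(2r)^{-\sigma}u_r=(1-\tau)(1-\eta)h_r+\eta\cA_rh_r-\eta\tau\cA_{2r}h_r .
\]
With $a$ as in Lemma \ref{key}, set
\[
b=(1-\tau)\bigl[(1-\eta)c_r+\eta a\bigr],\qquad c_{2r}=\tau c_r+b .
\]
The function $v=u_r+(2r)^\sigma b$ solves $\cJ_{2r}v-(2r)^{-\sigma}v=G$, where
\[
G=(1-\tau)(1-\eta)(h_r-c_r)+\eta(\cA_rh_r-a)-\eta\tau(\cA_{2r}h_r-a).
\]
Also,
\[
h_{2r}-c_{2r}=\bigl(h_{2r}-(2r)^{-\sigma}v\bigr)+\tau(h_r-c_r).
\]
We estimate the first term by Lemma \ref{loc}$(a)$ at scale $2r$. Then we use $[\,\cdot\,]_{2r}\le2^\theta[\,\cdot\,]_r$ and Lemma \ref{key}. Since $\tau+(1-\tau)(1-\eta)=1-(1-\tau)\eta$, the result is
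\begin{equation}\label{rec}
D_{2r}\le(1+C_1\theta)\bigl(1-(1-\tau)\eta+2\eta\xi\bigr)D_r ,
\end{equation}
with $C_1$ independent of $m$ and $\theta$.

Now choose $\theta=(1-\tau)\eta/(4C_1)$. Then $\theta\le\gamma/2$ for large $m$, and $p=Cm^\sigma$. Thus
\[
\xi\le C\bigl(L^{-\gamma/2}+m^{-1/2}+L^{n/2}m^{(\sigma-n)/2}\bigr).
\]
Because $n>\sigma$, we can fix first $L$ and then $m$ so that $\xi\le(1-\tau)/4$. Then \eqref{rec} gives
\[
D_{2r}\le\bigl(1-(1-\tau)\eta/4\bigr)D_r ,
\]
so $D_r\le r^{-\delta_0}$ for some $\delta_0>0$. Moreover,
\[
|c_{2r}-c_r|=(1-\tau)\eta\,|a-c_r|\le CD_r .
\]
Hence $c_r$ converges to a limit $\bar c$, with $|c_r-\bar c|\le Cr^{-\delta_0}$. Since $|h_r|\le1$, we have $|\bar c|\le1$. \qed

\subsection{Construction of correctors}
We next improve the probability bound. With overwhelming probability only a few cubes are bad, and each of them can be repaired with the barrier of Lemma \ref{weights}$(b)$.

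\begin{thm}\label{corr}
There is $\delta_1>0$ such that, for every $R\ge1$, the following holds with probability at least $1-C\exp(-R^{\delta_1})$. There are bounded continuous functions $\chi$ and $e$, and a smooth function $\phi$, such that $\cJ\chi=e$ in $\R^n$ and
\begin{align*}
|e-\bar c|&\le CR^{-\delta_1}+\cM^-\phi&&\text{in }B_R,\\
|\chi|+|\phi|&\le CR^{\sigma-\delta_1}\la x/R\ra^\gamma&&\text{in }\R^n.
\end{align*}
\end{thm}

\pf We may assume that $R$ is large. Put $\alpha=\delta_0/(n+2)$. Let $r$ be the least power of $2$ with $r^{1+2\alpha}\ge R$, and let $\varrho=r^{1+\alpha}$. We take $\chi=u_r$, and we let $e$ be the right-hand side of \eqref{err}. Then $|\chi|\le r^\sigma$ and $|e-\bar c|\le2$.

Cover $B_R$ by at most $Cr^{\alpha n}$ cubes $Q_\varrho(z)$ with $z\in2\varrho\Z^n$. Let $\hat h_z$ be the function of Lemma \ref{loc}$(b)$ for $V=B_{4\sqrt n\varrho}(z)$ and $c=\bar c$. Then
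\[
|h_r-\hat h_z|\le Cr^{-\alpha\gamma/2}\qquad\text{in }Q_{2\varrho}(z).
\]
Call $z$ \emph{bad} if $\sup_{Q_{2\varrho}(z)}|\hat h_z-\bar c|>r^{-\alpha\gamma/4}$. If $z$ is not bad, then $|e-\bar c|\le2r^{-\alpha\gamma/4}$ in $Q_\varrho(z)$, because $mr\le\varrho$.

By Theorem \ref{decay} and stationarity,
\[
\E\sup_{Q_{2\varrho}(z)}|h_r-\bar c|\le Cr^{\alpha-\delta_0}.
\]
So $z$ is bad with probability at most $Cr^{2\alpha-\delta_0}=Cr^{-\alpha n}$, and the expected number of bad points is bounded. The points split into boundedly many classes, in each of which the events are independent. The number $Y$ of bad points in one class satisfies $\E\exp(Y)\le\exp(2\E Y)\le C$. Hence, outside an event of probability $C\exp(-cN)$, there are at most
\[
N=r^{\alpha(\sigma-\gamma)/2}
\]
bad points in all.

Now set
\[
\phi(x)=C_2\sum_{z\text{ bad}}\varrho^\sigma\la(x-z)/\varrho\ra^\gamma .
\]
By Lemma \ref{weights}$(b)$ and the superadditivity of $\cM^-$, we have $\cM^-\phi\ge0$ everywhere. If $C_2$ is large, then $\cM^-\phi\ge2$ on every bad cube. Finally,
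\[
0\le\phi\le CN(\varrho/R)^{\sigma-\gamma}R^\sigma\la x/R\ra^\gamma\le CN^{-1}R^\sigma\la x/R\ra^\gamma .
\]
The theorem follows for small $\delta_1$. \qed

\section{Homogenization}\label{s4}

\subsection{The effective operator}
Let $F$ be a medium of scale $\ep\in(0,1]$. The dilation $\mathcal Dw(y)=\ep^\sigma w(y/\ep)$ is an order preserving isometry of $X$. For $f\in X$ and $T\ge1+\Lambda\|f\|$, the map
\begin{equation}\label{frozen}
(w,x)\mapsto T^{-1}F(f+T\mathcal Dw,\ep x)
\end{equation}
is a medium of scale $1$. Let $h_r$ and $\bar c$ be the objects that Section \ref{s3} attaches to it. The function $h_r^f=Th_r$ does not depend on $T$. We define
\[
\bar F(f)=T\bar c=\lim_{r\to\infty}\E\,h_r^f(0).
\]

\begin{lemma}\label{eff}
The operator $\bar F$ satisfies \eqref{ell}, and $|\bar F(0)|\le1$. For each $f$ and $T$ as above, with probability at least $1-C\exp(-c\ep^{-\delta_1})$ there are bounded continuous $\chi,e$ and a smooth $\phi$ such that
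\begin{equation}\label{cell}
\begin{aligned}
F(f+\mu(\chi,x),x)&=e(x)&&\text{in }\R^n,\\
|e-\bar F(f)|&\le CT\ep^{\delta_1}+\cM^-\phi&&\text{in }U,\\
|\chi|+|\phi|&\le CT\ep^{\delta_1}\la x\ra^\gamma&&\text{in }\R^n.
\end{aligned}
\end{equation}
\end{lemma}

\pf By \eqref{ell}, the function $r^\sigma\bigl(h_r^{f_2}+\cM^+(f_1-f_2)\bigr)$ is a supersolution of the equation solved by $r^\sigma h_r^{f_1}$. Hence $h_r^{f_1}-h_r^{f_2}\le\cM^+(f_1-f_2)$. Letting $r\to\infty$, and then exchanging $f_1$ and $f_2$, gives \eqref{ell} for $\bar F$. The bound on $\bar F(0)$ follows by taking $T=1$.

For \eqref{cell}, apply Theorem \ref{corr} to \eqref{frozen} with $R=R_0/\ep$, where $R_0\ge1$ and $U\subset B_{R_0}$. Then replace $\chi$, $\phi$ and $e$ by $T\ep^\sigma\chi(\cdot/\ep)$, $T\ep^\sigma\phi(\cdot/\ep)$ and $Te(\cdot/\ep)$. \qed

\subsection{Error estimates}
We can now state and prove the main result.

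\begin{thm}\label{main}
Let $0<\sigma<2$ and $n>\sigma$, and let $U\subset\R^n$ be a bounded open set satisfying a uniform exterior ball condition. There are $\delta>0$ and $C$, depending only on $n,\sigma,\lambda,\Lambda$ and $U$, such that the following holds for every medium $F$ of scale $\ep\in(0,1]$.

With probability at least $1-C\exp(-\ep^{-\delta})$, for all $g$ and $k$ with $\|g\|_{C^2(\R^n)}+\|k\|_{C^{0,1}(\R^n)}\le1$, the solutions of
\[
F(\mu(u,x),x)=k(x),\qquad \bar F(\mu(\bar u,x))=k(x)\qquad\text{in }U,
\]
with $u=\bar u=g$ outside $U$, satisfy
\[
\|u-\bar u\|_{L^\infty(\R^n)}\le C\ep^\delta .
\]
\end{thm}

\pf It suffices to bound $u-\bar u$ from above, since the medium $-F(-f,x)$ has the effective operator $-\bar F(-f)$. We may assume that $\ep$ is small. Put $t=\ep^b$, with $b>0$ to be fixed below, and $\rho=t^{2/(2-\sigma)}$.

\smallskip
\noindent{\it Step 1. A finite family of correctors.}
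Fix $\zeta\in C_c^\infty(B_2)$ with $0\le\zeta\le1$ and $\zeta=1$ in $B_1$. Consider the functions
\begin{equation}\label{test}
\psi(y)=\zeta(y/\rho)\Bigl(p\cdot y+\frac{|y|^2}{2t}\Bigr)+\bigl(1-\zeta(y/\rho)\bigr)w(y),
\end{equation}
where $|p|\le1/t$ and $\|w\|_{C^\beta(\R^n)}\le C_3$. Here $C_3$ is twice the constant of Corollary \ref{exist}$(c)$. We claim that for some fixed exponent $N$ and all small $t$:
\begin{itemize}
\item[(i)] $1+\Lambda\|\mu(\psi,0)\|\le t^{-N}$;
\item[(ii)] $\|\mu(\psi,x)-\mu(\psi,0)\|\le t^{-N}|x|^\beta$ for $|x|\le\rho/2$;
\item[(iii)] the set of all $\mu(\psi,0)$ contains a deterministic $t$-net $\mathcal N$, for the norm of $X$, with at most $\exp(t^{-N})$ elements.
\end{itemize}
For (i) and (ii), split the integrals at $|y|=\rho/2$. In $B_\rho$ the function $\psi$ is a quadratic polynomial with Hessian $I/t$, and $\|\psi\|_{C^\beta(\R^n)}$ is bounded by a power of $1/t$.

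For (iii), fix a large $N_1$. Two of the functions $\mu(\psi,0)$ are within $t$ of each other if the vectors $p$ differ by at most $t^{N_1}$ and the functions $w$ differ by at most $t^{N_1}$ in the ball of radius $t^{-N_1}$. It is therefore enough to record $p$, and the values of $w$ on a grid of mesh $ct^{N_1/\beta}$ in that ball, to within $ct^{N_1}$. The number of possible records is at most $\exp(t^{-N})$ for large $N$.

Let $s=t^{N_2}$, with $N_2$ so large that $s\le\rho/2$ and $t^{-N}s^\beta\le t$. Put $T=t^{-N}$, and fix $b$ so small that
\[
T\ep^{\delta_1}\le t^2s^2,\qquad T\le\ep^{-\delta_1/2}.
\]
By Lemma \ref{eff} and (iii), with probability at least $1-C\exp(-\ep^{-\delta_1/2})$ every $f\in\mathcal N$ has functions $\chi,e,\phi$ satisfying \eqref{cell}. We work on this event. The rest of the proof is deterministic.

\smallskip
\noindent{\it Step 2. Doubling variables.}
Put $\kappa=t^{\beta/2}$ and $\tilde u=u+\kappa\Psi$, with $\Psi$ from Lemma \ref{barrier}. Consider
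\[
\Phi(x,x')=\tilde u(x)-\bar u(x')-|x-x'|^2/2t .
\]
If $x'\notin U$ or $\dist(x,\R^n\setminus U)\le t$, then Corollary \ref{exist}$(c)$ gives
\[
\Phi(x,x')\le C\bigl(\kappa+t^\beta+|x-x'|^\beta\bigr)-|x-x'|^2/2t\le C_4\kappa .
\]
We shall show that $\sup(u-\bar u)\le C_4\kappa$. This proves the theorem.

Suppose not. Then $\Phi$ attains its maximum at a pair $(x_0,x_0')$ with $B_t(x_0)\subset U$, $x_0'\in U$ and $|x_0-x_0'|\le C\sqrt t$. Set
\[
p=(x_0-x_0')/t,\qquad w(y)=\bar u(x_0'+y)-\bar u(x_0'),
\]
and let $\psi$ be given by \eqref{test}. Compare $\Phi(x_0,x_0')$ with the values of $\Phi$ at $(x_0+y,x_0')$, at $(x_0+y,x_0'+y)$ and at $(x_0,x_0'+y)$. The first two comparisons give
\begin{equation}\label{above}
\tilde u(x_0+y)-\tilde u(x_0)\le\psi(y)\qquad\text{for all }y .
\end{equation}
The third gives $w(y)\ge p\cdot y-|y|^2/2t$. So $\bar u$ is touched from below at $x_0'$, and $\bar F(\mu(\bar u,x_0';p))\le k(x_0')$. It also follows that
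\[
\mu(\psi,0)\le\mu(\bar u,x_0';p)+t^{-1}|y|^2\mathbf 1_{B_{2\rho}} .
\]
The last function has norm $C\rho^{2-\sigma}/t=Ct$. Choose $f\in\mathcal N$ with $\|f-\mu(\psi,0)\|\le t$. By the ellipticity of $\bar F$,
\begin{equation}\label{Fbar}
\bar F(f)\le k(x_0')+Ct .
\end{equation}

\smallskip
\noindent{\it Step 3. The perturbed test function.}
Let $\chi,e,\phi$ be associated with $f$, and put
\[
\Theta(x)=\psi(x-x_0)+t\bigl(\la x-x_0\ra^\gamma-1\bigr)-\kappa\Psi(x)-\phi(x).
\]
At $x_0$ we have $u-\chi-\Theta\ge\tilde u(x_0)-Ct^2s^2$. For $|x-x_0|\ge s$, \eqref{above} and \eqref{cell} give
\[
u-\chi-\Theta\le\tilde u(x_0)-(cts^2-Ct^2s^2)\la x-x_0\ra^\gamma .
\]
So for small $t$ the maximum of $u-\chi-\Theta$ over $\R^n$ is attained at a point $x_1\in B_s(x_0)\subset U$. Near that point $\Theta$ is smooth. By Lemma \ref{comp}, (ii), Lemma \ref{weights}$(a)$ and Lemma \ref{barrier}$(a)$,
\[
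k(x_1)-e(x_1)\le\cM^+\bigl(\mu(\Theta,x_1)-f\bigr)\le Ct-\kappa-\cM^-\phi(x_1).
\]
On the other hand, \eqref{cell} and \eqref{Fbar} give
\[
e(x_1)\le k(x_0')+Ct+\cM^-\phi(x_1).
\]
Adding the two inequalities, we obtain
\[
t^{\beta/2}=\kappa\le Ct+k(x_0')-k(x_1)\le C\sqrt t .
\]
Since $\beta<1$, this is false for small $t$. \qed

\begin{cor}\label{homog}
In \eqref{isaacs}, let the index sets be countable and let $|k_{ab}|\le1$. Let the kernels satisfy the bounds in \eqref{lin} and be homogeneous of degree $-n-\sigma$ in $y$. Assume that the family $(|y|^{n+\sigma}K_{ab},k_{ab})$ is uniformly Lipschitz in $x$, is $\Z^n$-stationary, and has range of dependence $1$. Then Theorem \ref{main} holds with an operator $\bar F$ that does not depend on $\ep$. In particular, along $\ep=1/j$ the solutions converge almost surely to $\bar u$, uniformly and at an algebraic rate.
\end{cor}

\pf Homogeneity gives $\int(\mathcal Dw)K_{ab}\,dy=\int wK_{ab}\,dy$. So the medium \eqref{frozen} does not depend on $\ep$, and neither does $\bar F$. The last claim follows from the Borel-Cantelli lemma. \qed

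\section{Stationary ergodic media}\label{s5}

\subsection{Failure of homogenization}
Independence cannot be replaced by ergodicity in Theorem \ref{main}. The mechanism is that of singular Riesz products. A bias at each of many scales keeps the process, most of the time, in a set of very small density.

\begin{thm}\label{counter}
For suitable $0<\lambda<\Lambda$ there is a random normalized elliptic operator
\[
F(f,x)=\int_{\R^n}f(y)K(x,y)\,dy-q(x),\qquad K(x,y)=K(x,-y),
\]
which is stationary and ergodic under the translations of $\R^n$ and has the following property. There are $c>0$ and $R_i\to\infty$ such that the solutions of $\cJ u_i=0$ in $B_{R_i}$, $u_i=0$ outside $B_{R_i}$, satisfy
\[
\PP\bigl(u_i(0)\ge cR_i^\sigma\bigr)\ge\frac1{10},\qquad
\PP\bigl(u_i(0)\le-cR_i^\sigma\bigr)\ge\frac1{10}.
\]
\end{thm}

Thus the rescaled solutions $R_i^{-\sigma}u_i(R_i\,\cdot)$ do not approach any sequence of deterministic functions.

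\smallskip
\noindent{\it $[$Proof of Theorem \ref{counter}$]$}
Let $T_j=\exp(j^2)$, and let $\omega_1,\omega_2,\dots$ be independent and uniform on $\R/2\pi\Z$. Set $\vartheta_j(x)=x_1/T_j+\omega_j$. The numbers $1/T_j$ are rationally independent, so these phases form a stationary ergodic family.

Let $A(\vartheta)=1-b\cos\vartheta$. We choose $b<1$ so close to $1$ that the mean $\bar a$ of $\cos\vartheta$ with respect to $d\vartheta/A(\vartheta)$ is at least $0.95$. With $T_0=0$, define
\[
K(x,y)=A(\vartheta_j(x))\,|y|^{-n-\sigma}\qquad\text{for }\sqrt{T_{j-1}T_j}\le|y|<\sqrt{T_jT_{j+1}},\quad j\ge1,
\]
and let $\cL$ be the corresponding operator \eqref{lin}.

The function $(\cos\vartheta-\bar a)/A(\vartheta)$ has mean zero. By Fourier series, there is a smooth periodic function $\chi_0$ of $x_1$ with
\[
\int_{\R^n}\mu(\chi_0,x,y)\,|y|^{-n-\sigma}dy=\frac{\cos x_1-\bar a}{A(x_1)} .
\]
Put $\chi_j=T_j^\sigma\chi_0(\vartheta_j)$. Since $T_{j+1}/T_j\to\infty$, the part of $\|\mu(\chi_j,x)\|$ coming from outside the $j$-th annulus tends to zero. Hence, uniformly in $x$ and $\omega$,
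\begin{equation}\label{cob}
\cL\chi_j=\cos\vartheta_j-\bar a+o(1)\qquad\text{as }j\to\infty .
\end{equation}

For $i\ge1$ put $j_i=2^{i+1}$. Let $Z_i$ and $\hat\chi_i$ be the averages of $\cos\vartheta_j$ and of $\chi_j$ over $2^i<j<j_i$. Let $\zeta:\R\to[0,1]$ be Lipschitz, equal to $0$ on $(-\infty,1/4]$ and to $1$ on $[1/2,\infty)$. Define
\[
q_0=0,\qquad q_i=\bigl(1-\zeta(Z_i)\bigr)q_{i-1}+\zeta(Z_i)\cos\vartheta_{j_i}.
\]
Then $|q_i|\le1$, and the $q_i$ are uniformly Lipschitz because $\sum1/T_j<\infty$.

Let $R_i=(T_{j_i-1}T_{j_i})^{1/2}$. On $B_{R_i}$, the phases $\vartheta_j$ with $j\ge j_i$ oscillate by $o(1)$. Chebyshev's inequality gives $\PP(Z_l(0)>1/5)\le C2^{-l}$. So, with probability tending to $1$ as $i\to\infty$, we have $\zeta(Z_l)=0$ on $B_{R_i}$ for all $l>i$. It follows that $q=\lim q_i$ exists locally uniformly almost surely, and that $q=q_i$ on $B_{R_i}$ with probability tending to $1$. This defines $F$.

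We have $\PP(\cos\omega_{j_i}\ge0.91)>0.13$. So for large $i$, with probability at least $1/10$, both $q=q_i$ and $\cos\vartheta_{j_i}\ge0.9$ hold on $B_{R_i}$. Note that $\zeta(Z_i)\ge2Z_i-1$. On this event, \eqref{cob} therefore gives
\[
\cL u_i=q\ge-1+1.9\,\zeta(Z_i)\ge3.8\,Z_i-2.9\ge\cL(3.8\,\hat\chi_i)+\frac12\qquad\text{in }B_{R_i}.
\]
Moreover $|\hat\chi_i|\le CT_{j_i-1}^\sigma=o(R_i^\sigma)$.

Take $\varphi\in C_c^\infty(B_1)$ with $\varphi(0)<0$ and $\cM^+\varphi\le1/2$. Comparing $u_i-3.8\,\hat\chi_i$ with $R_i^\sigma\varphi(\cdot/R_i)$, we find
\[
u_i(0)\le\bigl(\varphi(0)+o(1)\bigr)R_i^\sigma .
\]
On the event $\cos\omega_{j_i}\le-0.91$, the same argument applied to $-u_i$ gives the opposite bound. Discarding finitely many $i$ completes the proof. \qed

\end{document}
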